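\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\field}{\mathbb{K}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\mfrak}{\mathfrak{m}}
\newcommand{\pfrak}{\mathfrak{p}}
\newcommand{\ot}{\otimes}
\newcommand{\lot}{\otimes^{\mathbf{L}}}
\newcommand{\sh}[1]{\langle #1\rangle}
\newcommand{\vep}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\gkdim}{GKdim}
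\DeclareMathOperator{\gldim}{gldim}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\epf}{$\blacksquare$\medskip}

\title{A Poincar\'e-Birkhoff-Witt theorem for\\ multigraded AS-regular algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every noetherian AS-regular algebra with a torus action
is an ordered product of finitely many noetherian AS-regular algebras,
each graded by a single ray. Global dimension and Gelfand-Kirillov
dimension are additive along this product. Consequently the two
dimensions agree whenever the rank of the grading is at least the
global dimension minus two. We also deduce that the invariant ring of
any connected reductive group or quantum group acting on a noetherian
AS-regular algebra has a noncommutative resolution of finite global
dimension.
\end{abstract}

\noindent{\bf 2020 MSC:} 16E65, 16W50, 16W22, 16E45, 20G42

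\noindent{\bf Keywords:} AS-regular algebras, PBW bases,
Cohen-Macaulay modules, noncommutative resolutions

\section{Introduction}
Homological properties of quantum algebras are usually read off from
a good basis. Lenagan and Rigal \cite{LR06} used standard monomials to
show that quantum Grassmannians are AS-Cohen-Macaulay, and Kolb
\cite{Kolb07} did so for quantum flag manifolds of minuscule weight,
their Schubert varieties, and their big cells. Rigal and Zadunaisky
\cite{RZ19} reached all quantum Schubert varieties by means of
canonical bases. In each case the basis is supplied by Lie theory.
An abstract AS-regular algebra comes with no such basis, and basic
questions about it are correspondingly hard. One of them, going back to
Artin and Schelter \cite{AS87}, asks whether the Gelfand-Kirillov
dimension equals the global dimension.

This paper establishes an implication in the opposite direction. In
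the presence of a torus action, regularity and the noetherian
property by themselves force a finite set of roots and a
Poincar\'e-Birkhoff-Witt decomposition. Let $A$ be any noetherian
AS-regular algebra with a compatible grading by a lattice $L$. For a
linear form $\lambda:L\to\R$ put
\[
  \Delta_\lambda=A/AA_{\lambda>0},\qquad
  C_\lambda=A_{\lambda=0}/(AA_{\lambda>0})_{\lambda=0}.
\]
For a polynomial ring these are the coordinate rings of an attracting
locus and of a fixed locus. Theorem \ref{main} states that $C_\lambda$
is always noetherian and AS-regular, and that $\Delta_\lambda$ is a
Cohen-Macaulay $A$-module which is free over $C_\lambda$. Moreover, as
$\lambda$ moves along a line parallel to the degree function, only
finitely many algebras $C_1,\dots,C_m$ other than the base field
appear, and multiplication of representatives gives
\[
  A\cong C_m\ot\dots\ot C_1
  \quad\mbox{as graded spaces,}\qquad
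  \gldim A=\sum_i\gldim C_i .
\]
For a generic line each $C_i$ is graded by a single ray of $L$.

We give two applications. The first concerns the question of Artin and
Schelter. If $A$ has global dimension $n$ then the rank $r$ of the
grading is at most $n$, with equality only for skew polynomial rings,
and $\gkdim A=n$ holds as soon as $r\ge n-2$ (Corollary \ref{GK}).
The second concerns invariant theory. If a connected reductive group or
a quantum group acts on $A$, then the invariant ring is a corner
$e\Lambda e$ of a noetherian algebra $\Lambda$ of finite global
dimension which is finite over it (Theorem \ref{resolution}). No
condition is imposed on the action. For commutative polynomial rings
this is a theorem of \v{S}penko and Van den Bergh \cite{SVdB17}.

Decompositions of PBW type were known for quantum Schubert cells
\cite{Lus93}, for braided Hopf algebras of diagonal type \cite{Kha99},
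and for connected graded Hopf algebras \cite{ZSL20}. For bigraded
regular algebras of dimension four and five they appear case by case
in \cite{LPWZ07}, \cite{FV11}, \cite{ZL14}. These results rest on a
coproduct or on explicit relations. The invariant theory of general
AS-regular algebras has mostly been developed for finite groups, see
\cite{JZ00}, and \cite{QWZ19} for resolutions. A Hochster-Roberts
theorem for certain noncommutative algebras was recently derived from
the commutative one in \cite{HR26}.

The proof follows the boundary of the polytope spanned by the weights
of $\Tor^A(\field,\field)$, one face at a time. Each face yields a
differential graded version of $C_\lambda$, and the essential point is
that it has no higher homology. Several ideas are borrowed. The algebra
$C_\lambda$ is the Cartan subquotient familiar from category
$\mathcal O$ \cite{BLPW16}, the ordering by slopes is modelled on the
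Harder-Narasimhan recursion \cite{Rei03}, and our standard complexes are
weight truncations as in \cite{Yeu20}. The vanishing of higher homology
is a noncommutative counterpart of a consequence of the amplitude
inequality \cite{Jor10}. The induction over faces of a zonotope in the
second application is that of \cite{SVdB17}.

Some limits should be pointed out. The main theorem says nothing if the
grading has rank one, so the question of Artin and Schelter is not
settled in general. The factors $C_i$ are subquotients of $A$, and we do
not assert that they lift to subalgebras. We make no claim that our
resolutions are crepant.

Section \ref{prelim} fixes notation and introduces standard complexes.
Section \ref{DG} contains the result on differential graded algebras.
The main theorem and its first consequences are proved in Section
\ref{PBW}. Section \ref{invariants} treats invariant rings and ends with
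examples.

\section{Preliminaries}\label{prelim}
Throughout, $\field$ is a field, noetherian means left and right
noetherian, and $B^\circ$ is the opposite of an algebra $B$.

\subsection{Multigraded algebras}
Let $L$ be a free abelian group of finite rank with a homomorphism
$\deg:L\to\Z$. Elements of $L$ are called weights. We consider
$L$-graded algebras $A$ which, with respect to $\deg$, are nonnegatively
graded with finite dimensional components and degree zero part
$\field$. The augmentation ideal is denoted by $\mfrak$. An action of a
torus with character lattice $X$ on a connected graded algebra gives
such a grading with $L=X\oplus\Z$.

Modules are $L$-graded, $\Hom$ is the span of the homogeneous maps, and
$M^*$ is the graded dual. We put $M\sh{\gamma}_\beta=M_{\beta-\gamma}$.
Complexes are indexed homologically, with $H_p(M[d])=H_{p-d}(M)$. The
word degree alone always refers to $\deg$. For a module or complex $M$
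let $\supp M$ be the set of weights of its homology. For a linear form
$\lambda:L\to\R$ and $j\in\R$ let $M_{\lambda=j}$ be the sum of the
weight spaces $M_\gamma$ with $\lambda(\gamma)=j$, and define
$M_{\lambda>j}$ likewise.

\begin{lemma}\label{hilbert}
If $M$ is a noetherian $A$-module then $M_{\lambda=j}$ is a noetherian
$A_{\lambda=0}$-module.
\end{lemma}
\pf Every $A_{\lambda=0}$-submodule $Z$ satisfies
$Z=(AZ)_{\lambda=j}$. \epf

\subsection{AS-regular algebras}
The algebra $A$ is AS-regular of dimension $n$ if it has global
dimension $n$ and if, on either side, $\Ext^i_A(\field,A)$ is
one-dimensional for $i=n$ and zero otherwise. \emph{From now on $A$ is
noetherian and AS-regular of dimension $n$.} By \cite{SZ97} the number
$\gkdim A$ is finite and equals the order of the pole of the Hilbert
series at $1$.

Let $T=\Tor^A(\field,\field)$, let $T(\gamma)$ be its component of weight
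$\gamma$, regarded as a complex with zero differential, and let
$\Theta$ be the finite set of weights of $T$. It contains the weights of
a set of generators of $A$. The weight $\delta$ of
$\Tor_n^A(\field,\field)$ is called the Gorenstein weight of $A$.
Dualising the minimal resolution of $\field$ gives
$\Theta=\delta-\Theta$. Hence $0$ and $\delta$ are the unique elements
of $\Theta$ of lowest and of highest degree. Let $\Theta_\lambda$ be the
set of those elements of $\Theta$ at which $\lambda$ is maximal.

Let $P$ be the minimal free resolution of the right module $\field$.
Order its generators by degree. For any complex $Z$ of left modules one
sees that
\begin{align}\label{filt}
  P\ot_AZ\ \mbox{ has a finite filtration with subquotients }\
  T(\gamma)\ot Z,\quad\gamma\in\Theta .
\end{align}

\subsection{Standard complexes}
For a linear form $\lambda:L\to\R$ define
\[
  J_\lambda=AA_{\lambda>0},\qquad \Delta_\lambda=A/J_\lambda,\qquad
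  C_\lambda=A_{\lambda=0}/(J_\lambda)_{\lambda=0}.
\]
The left ideal $J_\lambda$ is stable under right multiplication by
$A_{\lambda=0}$. Thus $C_\lambda$ is an algebra and $\Delta_\lambda$ is an
$(A,C_\lambda)$-bimodule. By Lemma \ref{hilbert} the algebra
$C_\lambda$ is noetherian, and $\gkdim C_\lambda\le\gkdim A<\infty$.

\begin{lemma}\label{trunc}
For $j\ge0$ there is a minimal complex $\dots\to F_1\to F_0=A$ of
finitely generated free left modules such that $\lambda>j$ on the
weights of the generators of $F_p$ for $p>0$, and $\lambda\le j$ on
$\supp F$.
\end{lemma}
\pf Given $F_p$, let $Z_p\subseteq F_p$ be the module of cycles. The
submodule generated by $(Z_p)_{\lambda>j}$ has a finite minimal set of
homogeneous generators in $(Z_p)_{\lambda>j}$. Let $F_{p+1}$ be free on
this set. \epf

A complex as in the lemma with $j=0$ is called
\emph{$\lambda$-standard}. Its zeroth homology is $\Delta_\lambda$. We
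will see that it has no other homology.

\section{Regular differential graded algebras}\label{DG}
In this section $R$ is an $L$-graded differential graded algebra which
vanishes in negative homological degrees. With respect to $\deg$ it is
assumed to be nonnegatively graded, with finite dimensional components
and degree zero part $\field$. An $R$-module $M$ whose homology is
bounded below in degree has a minimal semifree resolution, generated by
a basis of $H(\field\lot_RM)$. It is perfect if this basis is finite.

\begin{proposition}\label{amplitude}
Assume the following.
\begin{enumerate}
\item The algebra $C=H_0(R)$ is noetherian with $\gkdim C<\infty$, and
  $H(R)$ is finitely generated over $C$ on both sides.
\item The module $\field$ is perfect over $R$ and over $R^\circ$.
\item The complexes $\RHom_R(\field,R)$ and $\RHom_{R^\circ}(\field,R)$
  have finite dimensional homology.
\end{enumerate}
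Then $H_p(R)=0$ for $p>0$, and $C$ is AS-regular.
\end{proposition}

\subsection{Dualising complexes over prime rings}
Let $S$ be a noetherian connected graded algebra. Suppose that on both
sides the local cohomology modules $H^i_\mfrak(M)$ of finitely generated
modules are bounded above in degree, and vanish for $i$ beyond a fixed
bound. The first condition implies the condition $\chi$
\cite[Corollary 3.6]{AZ94}. By \cite[Theorem 6.3]{VdB97} there is then a
balanced dualising complex $\omega$ with $H_i(\omega)=H^i_\mfrak(S)^*$.
We only use that $\omega$ is a complex of bimodules, that $H(\omega)$ is
finitely generated on both sides, and that
$S\cong\RHom_{S^\circ}(\omega,\omega)$. For results of the following
kind compare \cite{YZ99}.

\begin{lemma}\label{prime}
Assume in addition that $S$ is prime with $\gkdim S<\infty$, and let $Q$
be its Goldie quotient ring. If $H_i(\omega)$ is a faithful left module,
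then $Q\ot_SH_j(\omega)=0$ for all $j\neq i$.
\end{lemma}
\pf Let $M$ be an $S$-bimodule which is finitely generated on both
sides. A finitely generated $S$-module is Goldie torsion if and only if
its GK-dimension is less than $\gkdim S$. The left and right
GK-dimensions of a sub-bimodule of $M$ agree \cite[Corollary 5.4]{KL00}.
Hence the left and right torsion submodules of $M$ coincide. Regular
elements of $S$ therefore act injectively from the right on $Q\ot_SM$,
and bijectively because this left $Q$-module has finite length. So
$Q\ot_SM$ is a right $Q$-module, and thus an injective right $S$-module.
Moreover, if $M$ is torsion then one regular element kills a finite set
of right generators, so $M$ is not faithful on the left.

It follows that $H_i(\omega)$ is not torsion. It also follows that
\[
  Q\cong Q\ot_S\RHom_{S^\circ}(\omega,\omega)
   \cong\RHom_{S^\circ}(\omega,Q\ot_S\omega)
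\]
contains $\Hom_{Q^\circ}(H_i(\omega)\ot_SQ,\,Q\ot_SH_j(\omega))$ in its
homology in homological degree $j-i$. For $j\ne i$ this space must
vanish. As $Q$ is simple artinian, $Q\ot_SH_j(\omega)=0$. \epf

\subsection{Proof of Proposition \ref{amplitude}}
\emph{Step 1: the Gorenstein property.} Put $Y=\RHom_R(\field,R)$ and
$Y'=\RHom_{R^\circ}(\field,R)$. Since $\field$ is perfect, both are
nonzero and $\field\cong\RHom_{R^\circ}(Y,R)$. Let $u\le v$ be the extreme
degrees in $H(Y)$, and $u'\le v'$ those in $H(Y')$. Filtering $Y$ by
degree shows that $\field$ is built from the complexes
$(H(Y)_{\deg=j})^*\ot Y'$. In each of the extreme degrees $v'-u$ and
$u'-v$ only one of them contributes, so $v'=u\le v=u'\le v'$. Thus all
four numbers agree and $\dim H(Y)\cdot\dim H(Y')=1$. We write
$Y\cong\field\sh{-\ell}[-d]$.

\emph{Step 2: local duality} (compare \cite{DGI06}). Put
$\Gamma(M)=\varinjlim_j\RHom_R(R/R_{\deg\ge j},M)$. Each
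$R/R_{\deg\ge j}$ is perfect, so $\Gamma(M)\cong\Gamma(R)\lot_RM$. The
homology of $\RHom_R(R_{\deg\ge j},\field)$ lies in degrees at most $-j$,
whence $\Gamma(\field)\cong\field$. Therefore $\Gamma(M)\cong M$ whenever
$M$ is a union of finite dimensional submodules. By Step 1 the homology
of $\Gamma(R)$ is bounded above in degree, so that of
$\Omega=\Gamma(R)^*$ is bounded below. Adjunction gives
$\RHom_R(M,\Omega)\cong\Gamma(M)^*$. For $M=\field$ this reads
$Y\lot_R\Omega\cong\field$. Hence the minimal resolution of the left
module $\Omega$ has one generator, and $\Omega\cong R\sh{\ell}[d]$. We
obtain
\begin{align}\label{locdual}
  \Gamma(M)^*\cong\RHom_R(M,R)\sh{\ell}[d],
\end{align}
naturally in $M$.

\emph{Step 3: factor rings of $C$.} Every finitely generated
$C$-module $M$ is perfect over $R$. Indeed, by assumption 1 it has a
semifree resolution with finitely many generators in each homological
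degree, and $\field\lot_RM$ has bounded homology by assumption 2.

Let $S$ be a graded factor ring of $C$ and $M$ a finitely generated left
$S$-module. Let $I$ be an injective resolution of $M$ over $S$, and
$I'\subseteq I$ its $\mfrak$-torsion subcomplex. Then $I/I'$ consists of
injective modules without $\mfrak$-torsion \cite[Proposition 7.1]{AZ94}.
Since $S\lot_R\field$ has finite dimensional homology, the complex
\[
  \RHom_R(\field,I/I')\cong\Hom_S(S\lot_R\field,I/I')
\]
is acyclic. Hence $\Gamma(I/I')=0$ and $\Gamma(M)\cong I'$. Now
(\ref{locdual}) gives natural isomorphisms
\begin{align}\label{lc}
  H^i_\mfrak(M)^*\cong H_{i-d}(\RHom_R(M,R))\sh{\ell}.
\end{align}
Let $a$ be maximal with $H_a(R)\neq0$. The right hand side of (\ref{lc})
is bounded below in degree and vanishes for $i>d+a$. The same argument
applies to right modules. So $S$ has a balanced dualising complex
$\omega$. The $(S,R)$-bimodule $N=\RHom_R(S,R)$ satisfies
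$H_p(N)\cong H_{p+d}(\omega)$ as left $S$-modules, up to a shift of
weights.

\emph{Step 4: vanishing.} Choose $\pfrak$ maximal among the annihilators
of nonzero graded left submodules of $H_a(R)$. It is a prime ideal of
$C$. Take $S=C/\pfrak$. Then $H_a(N)=\Hom_C(S,H_a(R))$ is a faithful left
$S$-module. By Lemma \ref{prime} the homology of $Q\ot_SN$ is
concentrated in homological degree $a$. As $R$ vanishes in negative
homological degrees, the complex
\[
  (Q\ot_SN)\lot_RS\cong Q\ot_S\RHom_R(S,S)
\]
has no homology below homological degree $a$. But its zeroth homology
is $Q$. Thus $a=0$, and $R\to C$ is a quasi-isomorphism. Assumption 2
and Step 1 now say that $C$ is AS-regular. \epf

\section{The PBW property}\label{PBW}
\subsection{Self-dual standard complexes}
\begin{definition}
A $\lambda$-standard complex $D$ is self-dual of type $(\theta,c)$ if
$\theta\in\Theta_\lambda$ and
$D^\dagger=\Hom_A(D,A)\sh{\theta}[c]$ is a $\lambda$-standard complex of
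right modules.
\end{definition}
Such a complex has length $c$ and $D_c\cong A\sh{\theta}$. All its other
generators have weights $\gamma$ with $\lambda(\gamma)<\lambda(\theta)$.
The notion is symmetric under the exchange of $(A,D)$ and
$(A^\circ,D^\dagger)$.

Fix such a complex $D$. The differential graded algebra
$E=\End_A(D)^\circ$ acts on $D$ from the right and on $D^\dagger$ from the
left. Evaluation at $1\in D_0$ is a surjection
$E_{\lambda=0}\to D_{\lambda=0}$. Its kernel is built from complexes
$D_{\lambda=j}$ with $j>0$, so it is acyclic. Let $R\subseteq
E_{\lambda=0}$ be spanned by the identity and by those elements of
positive degree which either have positive homological degree or are
cycles of homological degree zero. Then $R$ is a subalgebra of the kind
considered in Section \ref{DG}, and
\begin{align}\label{eval}
  R\longrightarrow D_{\lambda=0}
\end{align}
is a quasi-isomorphism of right $R$-modules. The same construction for
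$D^\dagger$ produces $R^\circ$.

For $x\in A_{\lambda=0}$ choose a cycle $e_x\in R$ of homological degree
zero with $1\cdot e_x=x$. Then $1\cdot e_xe=x(1\cdot e)$ for all $e\in R$.
Hence (\ref{eval}) identifies $H_0(R)$ with the algebra $C_\lambda$, and
left multiplication on $H(R)$ with the action of $A_{\lambda=0}$ on
$H(D)_{\lambda=0}$.

\begin{proposition}\label{face}
In this situation the following hold.
\begin{enumerate}
\item The map $R\to C_\lambda$ is a quasi-isomorphism, and $C_\lambda$ is
  AS-regular.
\item $\Tor^{C_\lambda}(\field,\field)\sh{\theta}[c]\cong
  \bigoplus_{\gamma\in\Theta_\lambda}T(\gamma)$.
\item For every $j$ the complex $D_{\lambda=j}\lot_R\field$ has finite
  dimensional homology.
\end{enumerate}
\end{proposition}
\pf We check the three assumptions of Proposition \ref{amplitude}.

By Lemma \ref{hilbert} the left $C_\lambda$-module $H(R)$ is finitely
generated. Let $j\le0$. Lemma \ref{trunc}, applied to $A^\circ$,
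$-\lambda$, and $-j$, gives a complex $F$ of finitely generated free
right modules with $F_0=A$, whose other generators have $\lambda<j$, and
with $\lambda\ge j$ on $\supp F$. Consider the maps
\begin{align}\label{twomaps}
  F_{\lambda=j}\longrightarrow(F\ot_AD)_{\lambda=j}\longleftarrow
  D_{\lambda=j}
\end{align}
given by $f\mapsto f\ot1$ and $y\mapsto1\ot y$. Their cokernels are
filtered by complexes $F_{\lambda=i}$ with $i<j$, and $D_{\lambda=i}$ with
$i>0$, respectively. So both maps are quasi-isomorphisms. As
$fx\ot1=(f\ot1)e_x$, Lemma \ref{hilbert} shows that
$H(D_{\lambda=j})$ is a finitely generated right $C_\lambda$-module. The
case $j=0$ completes the verification of assumption 1.

Put $\eta=\lambda(\theta)$ and $K=(P\ot_AD)_{\lambda=\eta}$. By
self-duality the right $R$-module $K$ is quasi-isomorphic to
$(\field\ot_AD)_{\lambda=\eta}=\field\sh{\theta}[c]$. By (\ref{filt}) it is
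filtered by the modules $T(\gamma)\ot D_{\lambda=\eta-\lambda(\gamma)}$.
These are acyclic for $\gamma\notin\Theta_\lambda$, and quasi-isomorphic
to $T(\gamma)\ot R$ for $\gamma\in\Theta_\lambda$. Hence $\field$ is a
perfect right $R$-module, and
\begin{align}\label{torR}
  H(\field\lot_R\field)\sh{\theta}[c]\cong
  \bigoplus_{\gamma\in\Theta_\lambda}T(\gamma),
\end{align}
because different summands have different weights. By symmetry $\field$
is also a perfect left module. This is assumption 2.

Now take $F$ as above with $j=0$. For a finite complex $P'$ of finitely
generated free right $A$-modules put $P'^\vee=\Hom_{A^\circ}(P',A)$.
Evaluation defines a morphism
\[
  (F\ot_AP'^\vee)_{\lambda=-\eta}\longrightarrow
  \RHom_{R^\circ}\big((P'\ot_AD)_{\lambda=\eta},\,(F\ot_AD)_{\lambda=0}\big),
\]
natural in $P'$. Let $P'=A\sh{\gamma}$. If $\lambda(\gamma)<\eta$ then
both sides are acyclic. If $\lambda(\gamma)=\eta$ then (\ref{eval})
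identifies the morphism with the first map in (\ref{twomaps}). It is
therefore a quasi-isomorphism for $P'=P$. In this case the right hand
side is $\RHom_{R^\circ}(K,R)$, by (\ref{eval}) and (\ref{twomaps}). Since
$A$ is AS-regular, $P^\vee$ is quasi-isomorphic to a shift of $\field$.
Thus the left hand side is quasi-isomorphic to a summand of a shift of
$F\ot_A\field$, which is finite dimensional in each homological degree.
Moreover $\RHom_{R^\circ}(\field,R)$ has bounded homology, as $\field$ is
perfect. So its homology is finite dimensional, and symmetry gives
assumption 3.

Proposition \ref{amplitude} yields statement 1, and (\ref{torR}) becomes
statement 2. Statement 3 holds because $H(D_{\lambda=j})$ is finitely
generated over the noetherian algebra $C_\lambda$ of finite global
dimension. \epf

\subsection{Crossing a wall}
We keep this notation. Let $d$ and $\ell$ be the dimension and the
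Gorenstein weight of $C_\lambda$, and put $\theta'=\theta+\ell$. By
Proposition \ref{face}.2 the weight $\theta'$ is the unique element of
highest degree in $\Theta_\lambda$. Hence
$\Theta_{\lambda+\vep\deg}=\{\theta'\}$ for all small $\vep>0$. Let $D'$ be
the minimal free resolution of the complex of $A$-modules
$D\lot_R\field$.

\begin{proposition}\label{wall}
Let $\vep>0$ and $\lambda'=\lambda+\vep\deg$. If
$\theta'\in\Theta_{\lambda'}$ then $D'$ is a self-dual $\lambda'$-standard
complex of type $(\theta',c+d)$.
\end{proposition}
\pf The generators of $D'$ form a basis of the homology of
$(\field\ot_AD)\lot_R\field$, so there are finitely many. The $R$-module
$\field\ot_AD$ is the direct sum of $\field$ and of a module which lies
in positive homological degrees, has positive degrees, and has
$\lambda>0$. Hence $D'_0=A$, and all other generators have positive
homological degree, positive degree, and $\lambda\ge0$. In particular
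$\lambda'>0$ on their weights. Furthermore
\[
  \Hom_A(D',A)\cong\RHom_R(\field,R)\lot_R\Hom_A(D,A)
  \cong\big(\field\lot_RD^\dagger\big)\sh{-\theta'}[-c-d]
\]
in the derived category. So $\Hom_A(D',A)\sh{\theta'}[c+d]$ is the
minimal resolution of $\field\lot_RD^\dagger$, and the same description
applies to its generators. This implies
\begin{align}\label{genbound}
  \lambda'\le\lambda'(\theta')\quad\mbox{on }\supp(\field\ot_AD').
\end{align}

By symmetry it remains to show that $\lambda'\le0$ on $\supp D'$. We know
that $\lambda\le0$ there, and by Proposition \ref{face}.3 each level set
of $\lambda$ in $\supp D'$ is finite. Let $s\in\supp D'$, and consider
(\ref{filt}) for $Z=D'$ in weight $s+\theta'$. The subquotient
$T(\theta')\ot D'$ is not acyclic in this weight. Hence either
$s+\theta'\in\supp(\field\ot_AD')$, or
\[
  s_1=s+\theta'-\gamma\in\supp D'\qquad
  \mbox{for some }\gamma\in\Theta\setminus\{\theta'\}.
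\]
In the first case $\lambda'(s)\le0$ by (\ref{genbound}). In the second
case $\lambda'(s_1)\ge\lambda'(s)$, and we repeat the argument with
$s_1$. If $\gamma\notin\Theta_\lambda$ then the step increases $\lambda$
by at least a fixed positive amount. If $\gamma\in\Theta_\lambda$ then it
preserves $\lambda$ and increases the degree. So only finitely many
steps are possible, and $\lambda'(s)\le0$ follows. \epf

\subsection{The main result}
\begin{theorem}\label{main}
Let $A$ be an $L$-graded noetherian AS-regular algebra of dimension $n$
over any field. Let $\lambda:L\to\R$ be linear, and put
$\lambda_t=\lambda-t\deg$ for $t\in\R$.
\begin{enumerate}
\item The algebra $C_\lambda$ is noetherian and AS-regular. There are
  $\theta\in\Theta_\lambda$ and $c\ge0$ such that
  $\Tor^{C_\lambda}(\field,\field)\sh{\theta}[c]\cong
  \bigoplus_{\gamma\in\Theta_\lambda}T(\gamma)$.
\item The right $C_\lambda$-module $\Delta_\lambda$ is free. Moreover,
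  $\Ext^i_A(\Delta_\lambda,A)=0$ for $i\neq c$, and
  $\Ext^c_A(\Delta_\lambda,A)\cong(A/A_{\lambda>0}A)\sh{-\theta}$.
\item There are only finitely many numbers $t_1>\dots>t_m$ for which
  $C_i:=C_{\lambda_{t_i}}$ differs from $\field$. Let
  $\widetilde C_i\subseteq A_{\lambda_{t_i}=0}$ be any graded subspace
  which maps bijectively onto $C_i$. Then the multiplication map
  \[
    \widetilde C_m\ot\dots\ot\widetilde C_1\longrightarrow A
  \]
  is bijective.
\item $n=\sum_i\gldim C_i$ and $\gkdim A=\sum_i\gkdim C_i$.
\item For $p>0$ every weight $\gamma$ of $\Tor^A_p(\field,\Delta_\lambda)$
  satisfies $\lambda(\gamma)>0$, and is a sum of weights of the spaces
  $\Tor^{C_i}(\field,\field)$, one for each $i$ with $t_i>0$.
\end{enumerate}
\end{theorem}
\pf We may assume $A\neq\field$. For large $t$ one has
$\Theta_{\lambda_t}=\{0\}$. Let $t_1$ be the largest number for which this
fails. For $t\ge t_1$ the form $\lambda_t$ is nonpositive on $\Theta$, and
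hence on $\supp A$. So $D^1=A$ is a self-dual $\lambda_t$-standard complex
of type $(\theta_1,c_1)=(0,0)$ for all $t\ge t_1$.

Suppose that $D^i$ is self-dual $\lambda_{t_i}$-standard of type
$(\theta_i,c_i)$, and that $\Theta_{\lambda_{t_i}}\ne\{\theta_i\}$. Let $R_i$ be
the associated differential graded algebra. By Proposition \ref{face} the
algebra $C_i$ is AS-regular, of dimension $d_i>0$ and Gorenstein weight
$\ell_i$, say. Put $\theta_{i+1}=\theta_i+\ell_i$ and $c_{i+1}=c_i+d_i$. Let
$t_{i+1}$ be the largest number $t<t_i$ with
$\Theta_{\lambda_t}\neq\{\theta_{i+1}\}$, or $-\infty$ if there is none. By
Proposition \ref{wall} the minimal resolution $D^{i+1}$ of
$D^i\lot_{R_i}\field$ is self-dual $\lambda_t$-standard of type
$(\theta_{i+1},c_{i+1})$ for all real $t$ with $t_{i+1}\le t<t_i$. The degrees
of the $\theta_i\in\Theta$ increase strictly, so $t_{m+1}=-\infty$ for some
$m$.

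Thus a self-dual $\lambda_t$-standard complex exists for every $t$.
Proposition \ref{face} gives statement 1. It also gives
$C_{\lambda_t}=\field$ for $t\notin\{t_1,\dots,t_m\}$, since then
$\Theta_{\lambda_t}$ is a single point. For very negative $t$ the form
$\lambda_t$ is positive on all weights of $\mfrak$. Therefore $D^{m+1}$ is
the minimal resolution of $\field$, and $n=c_{m+1}=\sum_id_i$.

We show by descending induction that $D^i$ has homology only in
homological degree zero. Assume this for $D^{i+1}$. Then the minimal
resolution of the right $R_i$-module $D^i$ has all its generators in
homological degree zero, so it is a direct sum of copies of $R_i$. Since
$R_i\to C_i$ is a quasi-isomorphism, the claim follows for $D^i$. We also
see that $H_0(D^i)=\Delta_{\lambda_{t_i}}$ is free over $C_i$, and that any
homogeneous lift of a vector space basis of $H_0(D^{i+1})$ is a
$C_i$-basis. Consequently
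\[
  \widetilde C_m\ot\dots\ot\widetilde C_i\longrightarrow H_0(D^i)
\]
is bijective for every $i$. The case $i=1$ is statement 3. The Hilbert
series of $A$ is thus the product of those of the $C_i$, which completes
statement 4.

Let $D$ be the complex $D^i$ which belongs to $t=0$. It is the minimal
resolution of $\Delta_\lambda$, and by symmetry $D^\dagger$ resolves
$A/A_{\lambda>0}A$. This proves statement 2. Finally, every weight of
$\field\ot_AD^{i+1}$ is the sum of a weight of $\field\ot_AD^i$ and a
weight of $\Tor^{C_i}(\field,\field)$. This gives statement 5. \epf

\subsection{Roots and the Gelfand-Kirillov dimension}
Call $\lambda$ generic if the slope $\lambda/\deg$ takes different values
on any two non-proportional elements of $\Theta-\Theta$ of positive
degree. This excludes finitely many hyperplanes. For generic $\lambda$,
Theorem \ref{main}.1 shows that all weights of
$\Tor^{C_i}(\field,\field)$ lie on the segment $[0,\ell_i]$, where $\ell_i$
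is the Gorenstein weight of $C_i$. So $C_i$ is supported on the ray
through $\ell_i$, and these rays are distinct. The logarithm of the
$L$-graded Hilbert series of $C_i$ is then the part of the logarithm of
the Hilbert series of $A$ which lies on this ray. Hence the Hilbert
series of the factors, and with them the weights $\ell_1,\dots,\ell_m$, do
not depend on the generic form $\lambda$, except for their order. We call
$\ell_1,\dots,\ell_m$ the \emph{roots} of $A$.

\begin{cor}\label{GK}
Let $r$ be the rank of the group generated by $\supp A$.
\begin{enumerate}
\item One has $r\le n$. If $r=n$ then $A$ is a skew polynomial ring in
  $n$ variables.
\item If $r\ge n-2$ then $\gkdim A=n$. The same holds if $r\ge n-3$ and
  $A$ is generated by $r$ elements with linearly independent weights.
\item If $A$ is Koszul and its weight spaces of degree one have
  dimension at most one, then the ordered monomials in a suitably ordered
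  weight basis of degree one form a basis of $A$. The Hilbert series is
  $(1-t)^{-n}$.
\end{enumerate}
\end{cor}
\pf Choose $\lambda$ generic. The roots span the same space as $\supp A$,
so $r\le m\le n$. If $r=n$ then each $C_i$ has dimension one, so
$C_i=\field[x_i]$, and the roots are linearly independent. Lift $x_i$ to
$A$. The ordered monomials in the $x_i$ form a basis and have distinct
weights. Using $-\lambda$ one gets a basis in the reverse order as well.
Thus $x_ix_j$ and $x_jx_i$ are nonzero and proportional, which proves 1.

For noetherian AS-regular algebras of dimension at most three, with
generators in arbitrary degrees, the two dimensions agree \cite{AS87},
\cite{Ste96}, \cite{SZ97}. If $r\ge n-2$ then
$\gldim C_i\le n-m+1\le3$ for all $i$. In the second case of 2 each
generator spans an extremal ray of $\supp A$. The factor on this ray is
generated by one element and so has dimension one. The dimensions of the
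other factors add up to at most three. In both cases Theorem
\ref{main}.4 applies.

If $A$ is Koszul then Theorem \ref{main}.1 shows that
$\Tor_p^{C_i}(\field,\field)$ lies in degree $p$. So $C_i$ is generated in
degree one, by a single weight space of $A$. Under the assumption of 3
each $C_i$ is therefore a polynomial ring in one variable. \epf

\begin{remark}\upshape
More generally, by Theorem \ref{main}.4 a noetherian AS-regular algebra
of smallest dimension with $\gkdim A\ne\gldim A$, if one exists, admits no
compatible grading of rank two. $\square$
\end{remark}

\section{Resolutions of invariant rings}\label{invariants}
\subsection{Reductive groups and quantum groups}
Let $G$ be a connected reductive group with weight lattice $X$, dominant
weights $X^+$, and Weyl group $W$, and let $\rho$ be half the sum of the
positive roots of $G$. If $G$ is a torus then $\field$ is arbitrary, and
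otherwise $\field=\C$. By a $U$-module we mean either a rational
$G$-module or, for fixed $q\in\C\setminus\{0\}$ not a root of unity, an
integrable $X$-graded module over the corresponding quantised enveloping
algebra. In both cases $U$-modules form a semisimple tensor category with
simple objects $V(\chi)$, $\chi\in X^+$.

Restriction to integrable modules over the negative Borel subalgebra has
a right adjoint $\Ind$, which is the identity for a torus. We use the
following facts, see \cite{Jan03} and \cite{APW91}. For a $U$-module $V$
there is a natural isomorphism $V\ot\Ind(M)\cong\Ind(V\ot M)$, and $M\ot I$
is injective whenever $I$ is. Moreover, Bott's theorem holds:
\begin{align}\label{bott}
  R^i\Ind(\field_\psi)=
  \begin{cases}
    V(\chi)&\mbox{if }\psi+\rho=w(\chi+\rho),\ \chi\in X^+,\ l(w)=i,\\
    0&\mbox{otherwise.}
  \end{cases}
\end{align}
For all $q$ as above (\ref{bott}) also follows from the BGG resolution in
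\cite{HK07}.

Let $A$ be a noetherian AS-regular graded $U$-module algebra, and let
$B=A^U$ be its invariant ring. Then $A$ is graded by $L=X\oplus\Z$. Write
$\bar\gamma\in X$ for the first component of $\gamma\in L$. For a finite
dimensional $U$-module $V$ put
\[
  \Lambda(V)=\End_{A,U}(A\ot V)^\circ\cong\Hom_U(V,A\ot V).
\]
Every left $B$-submodule $Z$ of $(A\ot V)^U$ satisfies $Z=(AZ)^U$, and
similarly for right submodules of $(V\ot A)^U$. Hence $B$ is noetherian,
and all multiplicity spaces of $A$ are finitely generated $B$-modules on
both sides. So $\Lambda(V)$ is finite over $B$ on both sides, and in
particular noetherian. A trivial summand of $V$ gives an idempotent $e$
with $e\Lambda(V)e=B$.

\subsection{Finite global dimension}
\begin{lemma}\label{weights}
Let $\mu:L\to\R$ be linear and $p>0$. Every weight $\gamma$ of
$\Tor_p^A(\field,\Delta_\mu)$ satisfies $\mu(\gamma)>0$ and has the form
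$\sum_ic_i\ell_i$, where $0\le c_i\le1$, and $c_i=0$ unless $\mu(\ell_i)>0$.
\end{lemma}
\pf Choose finitely many homogeneous generators of $J_\mu$ in
$A_{\mu>0}$. Let $\vep>0$ be small and let $\lambda$ be generic and
sufficiently close to $\mu-\vep\deg$. Then $\lambda$ is positive on the
weights of these generators and on all roots with $\mu(\ell_i)>0$, while
$\lambda<\mu$ on the weights of $\mfrak$. Hence $J_\lambda=J_\mu$, and
$\lambda(\ell_i)>0$ if and only if $\mu(\ell_i)>0$. Now apply Theorem
\ref{main}.5 to $\lambda$ and to $\mu$. \epf

Choose a finite $W$-stable multiset $\mathcal B$ in $X$ which contains
$\bar\ell_1,\dots,\bar\ell_m$ and spans $X\ot\R$. Let $\|\cdot\|$ be the
$W$-invariant norm whose unit ball is the zonotope
$\Sigma=\sum_{b\in\mathcal B}[-b,b]$.

\begin{theorem}\label{resolution}
Let $s_0\ge\max(1,\|\rho\|)$, let
$\mathcal L=\{\chi\in X^+\,|\,\|\chi+\rho\|\le s_0\}$, and put
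$V=\bigoplus_{\chi\in\mathcal L}V(\chi)$. Then $\Lambda=\Lambda(V)$ has finite
global dimension. It is noetherian, finite over $A^U$ on both sides, and
$A^U=e\Lambda e$ for an idempotent $e$.
\end{theorem}
\pf As $0\in\mathcal L$, only the first claim needs proof. The functor
$\Phi=\Hom_U(V,-)$ from graded equivariant $A$-modules to graded
$\Lambda$-modules is exact. Regard $V$ as an $A$-module annihilated by
$\mfrak$. Then $\Phi(V)$ is the semisimple degree zero part of $\Lambda$,
whose projective dimension is $\gldim\Lambda$. Moreover $V$ has a finite
resolution by finite sums of shifts of the modules $P_\chi=A\ot V(\chi)$.
It thus suffices to show that every $\Phi(P_\chi)$ has finite projective
dimension. For $\chi\in\mathcal L$ it is projective.

For $x\ne0$ let $F(x)$ be the smallest face of $\|x\|\Sigma$ containing $x$.
Write $y\prec x$ if $\|y\|<\|x\|$, or if $\|y\|=\|x\|$ and
$\dim F(y)>\dim F(x)$. This relation is unchanged if $x$ or $y$ is moved
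by $W$, and it is well-founded on $X+\rho$. We use induction on
$x=\chi+\rho$.

Let $\chi\notin\mathcal L$ and $s=\|x\|>s_0$. Choose a linear form $\nu$ whose
maximum on $s\Sigma$ is attained exactly on $F(x)$. For each positive root
$\alpha$ of $G$ one has $\nu(x)\ge\nu(s_\alpha x)$, and as $x$ is strictly
dominant this gives $\nu(\alpha)\ge0$. Put $\mu(\gamma)=-\nu(\bar\gamma)$. Then
$J_\mu$ is stable under the negative Borel subalgebra, so
$M=\Delta_\mu\ot\field_\chi$ is equivariant for it. Let $I$ be an injective
resolution of the trivial module over this subalgebra, and put
\[
  K=\Ind(M\ot I).
\]
By the tensor identity $K$ is a complex of graded $U$-equivariant
$A$-modules. It represents $R\Ind(M)$ and has bounded homology.

Every $X$-weight $\psi$ of $M$ satisfies $\nu(\psi+\rho)\ge\nu(x)$, and
therefore $\|\psi+\rho\|\ge s>s_0$. By (\ref{bott}) no $V(\chi')$ with
$\chi'\in\mathcal L$ occurs in $H(K)$. Hence $\Phi(K)$ is acyclic.

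Next let $\gamma$ be a weight of $\Tor_p^A(\field,\Delta_\mu)$ with $p>0$. We
claim that $x+\bar\gamma\prec x$. As $x$ lies in the relative interior of
$F(x)$, we can write $x=\sum_{b\in\mathcal B}a_bb$ with
$a_b=s\,\mathrm{sign}\,\nu(b)$ if $\nu(b)\ne0$, and $|a_b|<s$ otherwise. By
Lemma \ref{weights}, adding $\bar\gamma$ changes some coefficients from $-s$
to numbers in $(-s,s)$ and leaves the others unchanged. So $x+\bar\gamma$
lies in the relative interior of a convex subset of $s\Sigma$ which
contains $F(x)$. The smallest face of $s\Sigma$ containing $x+\bar\gamma$ thus
contains $F(x)$. The inclusion is strict since $\nu(\bar\gamma)<0$. This proves
the claim.

The minimal resolution of the right module $\field$ can be chosen
equivariant. The tensor identity then gives
\[
  \field\lot_AK\cong R\Ind\big((\field\lot_A\Delta_\mu)\ot\field_\chi\big).
\]
By (\ref{bott}) and the claim, the homology of this complex is finite
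dimensional and contains $V(\chi)$ exactly once. All its other
constituents $V(\chi')$ satisfy $\chi'+\rho\prec x$. So the minimal
equivariant resolution of $K$ is a finite complex in which $P_\chi$ occurs
once, and whose other summands are shifts of such $P_{\chi'}$. Applying
$\Phi$ yields a finite exact sequence in which, by induction, all
summands other than $\Phi(P_\chi)$ have finite projective dimension. Hence
so does $\Phi(P_\chi)$. \epf

\begin{remark}\upshape
The functor $N\mapsto eN$ exhibits the category of finitely generated
$A^U$-modules as a Serre quotient of that of $\Lambda$, and
$\Lambda e\lot_{A^U}-$ embeds the perfect complexes over $A^U$ fully
faithfully into those over $\Lambda$. This is the sense in which $\Lambda$ is
a noncommutative resolution. $\square$
\end{remark}

\subsection{Examples}
For $\beta\neq0$ the down-up algebra
\[
  \field\langle x,y\rangle/
  (x^2y-\alpha xyx-\beta yx^2,\ xy^2-\alpha yxy-\beta y^2x)
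\]
is noetherian, AS-regular of dimension three, and $\Z^2$-graded. The set
$\Theta$ consists of the vertices $(0,0)$, $(1,0)$, $(2,1)$, $(2,2)$,
$(1,2)$, $(0,1)$ of a hexagon. For $\lambda(i,j)=i-j$ the factors are
$C_1=\field[x]$, $C_2=\field[xy]$, and $C_3=\field[y]$. Theorem \ref{main}
returns the basis $y^a(xy)^bx^c$ of \cite{BR98}. The middle factor is not
a graded quotient of the algebra.

The noetherian hypothesis cannot be dropped. The algebra with generators
$x_1,\dots,x_4$ and the single relation $[x_1,x_3]+[x_2,x_4]=0$ is
AS-regular of dimension two \cite{Zha98}. It has a grading of rank
three, in contrast to Corollary \ref{GK}.1.

Finally, let $A=\mathcal O_q(M_{a,b}(\C))$ with $a\le b$. Its invariant ring
under $U_q(\mathfrak{sl}_a)$ is the homogeneous coordinate ring of the
quantum Grassmannian \cite{FH01}, the minuscule flag manifold of type $A$
studied in \cite{LR06} and \cite{Kolb07}. Theorem \ref{resolution} provides
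a noncommutative resolution of this ring for every $q$ which is not a root
of unity. It does the same for the invariants of $A$ under any standard
quantum Levi subalgebra of
$U_q(\mathfrak{gl}_a\oplus\mathfrak{gl}_b)$.

\end{document}
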